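# Feynman periods of weight at most seven

Claude

*Autonomous unpublished manuscript*

**Contents**

1. Introduction
2. Graph motives with logarithmic coefficients
3. Single-valued cycles
4. Degenerate Laplacians and weights
5. Proof of theorems 2.4 and 1.1

## 1 Introduction

All graphs in this paper are finite and carry neither masses nor external momenta.

**1. Feynman periods.** Let $G$ be a connected graph with edge set $E$. Set $\Psi_G(\alpha)=\sum_{F}\prod_{e\notin F}\alpha_e$, where $F$ runs over the spanning trees. The Feynman periods of $G$ are the convergent projective integrals
$$
\int_{\alpha_e>0}\frac{R(\alpha)}{\Psi_G(\alpha)^k}\,\Omega,\qquad R\in\mathbb Q[\alpha],\quad k\in\mathbb Z, \tag{1}
$$
where $\Omega$ is the standard projective volume form. They include the residues of the primitively divergent graphs in every even space-time dimension.

The first periods of $\phi^4$ theory are
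$$
1,\qquad 6\zeta(3),\qquad 20\zeta(5),\qquad 36\zeta(3)^2,\qquad \tfrac{441}{8}\zeta(7). \tag{2}
$$
At six loops one meets $\zeta(3,5)$ [BK], and for large graphs the hypersurface $\Psi_G=0$ is of a very general nature [BB], [BS]. Nevertheless such simple numbers as $\pi^2$, $\pi^4$, $\pi^6$ and Catalan's constant have never been found among the integrals (1).

**2. The main result.** Bloch, Esnault and Kreimer [BEK] attached to $G$ a relative cohomology group $\mathrm{mot}_G$, together with a Betti homology class $\sigma_G$ given by the domain of integration. Following Brown [Br1], let $\mathcal{FP}$ be the $\mathbb Q$-span of the motivic periods $[\mathrm{mot}_G,\sigma_G,\eta]^{\mathfrak m}$, for all graphs $G$ and all de Rham classes $\eta$. It contains the motivic lifts of the integrals (1), and it is stable under the motivic Galois group.

We write $W$ for the weight filtration. It is normalized as in Hodge theory, so that $\zeta^{\mathfrak m}(k)$ lies in $W_{2k}$. The weight in the title is the customary one, half as large.

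**Theorem 1.1.** *Every element of $W_{14}\mathcal{FP}$ is a rational linear combination of*
$$
1,\qquad \zeta^{\mathfrak m}(3),\qquad \zeta^{\mathfrak m}(5),\qquad \zeta^{\mathfrak m}(3)^2,\qquad \zeta^{\mathfrak m}(7).
$$

Thus, whatever the number of loops, a motivic Feynman period of weight at most seven is a single-valued multiple zeta value in the sense of [Br3]. By (2) the values of all five elements occur. The six-loop period mentioned above indicates that nothing of this kind holds in weight eight.

**Corollary 1.2.** *a) The periods $\zeta^{\mathfrak m}(2)$, $\zeta^{\mathfrak m}(4)$, $\zeta^{\mathfrak m}(6)$ do not belong to $\mathcal{FP}$. Neither do their products with $\zeta^{\mathfrak m}(2j+1)$, $j\ge1$.*

*b) Let $\xi$ lie in the Galois representation generated by a motivic Feynman period of any weight. If $\xi\in W_{14}$, then its value is a rational combination of the $\phi^4$ periods (2).*

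Indeed, the representation generated by $\zeta^{\mathfrak m}(2k)\zeta^{\mathfrak m}(2j+1)$ contains $\zeta^{\mathfrak m}(2k)$.

These statements about motivic periods are unconditional. To conclude that the real number $\pi^2$ is not a combination of integrals (1), one would also need Grothendieck's period conjecture.

**3. Earlier results.** Brown [Br1] proved that each $W_k\mathcal{FP}$ is finite dimensional and that $W_2\mathcal{FP}=\mathbb Q$. He conjectured that $\zeta^{\mathfrak m}(2)\notin\mathcal{FP}$, which is the first case of corollary 1.2a. Panzer and Schnetz [PS] observed the absence of small even zeta values in a large number of computed periods. They conjectured that the span of the $\phi^4$ periods is Galois stable, and corollary 1.2b is the numerical form of this conjecture up to weight seven. A related pattern in massless propagators was found by Baikov and Chetyrkin [BC]. Recently Portner [P] showed that the canonical integrals of primitive Borel forms, which are special integrals (1), are single-valued multiple zeta values.

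The proof uses several known techniques. The weight filtration of a relative cohomology group is analysed through the faces of the domain of integration, as in [G] for a quadric and a simplex and in [Br1] for graphs. The logarithmic coefficients below are a formal version of the Mellin transform of [GL], which was applied to Feynman integrals in [BBKP]. The link between integrals over complex points and single-valued periods comes from [KLT], [Br3], [BD]. The incidence variety of s. 3.3 appears in [BEK], and the rescaling in s. 4.2 is a parametric form of the conformal symmetry used in [Sch].

**4. The structure of the paper.** In chapter 2 we lift $\sigma_G$ to a cycle with logarithmic coefficients and correct it by an explicit product of Gamma factors. In chapter 3 we show that the corrected cycle is single-valued in a certain quotient, which corresponds to two-dimensional space-time. In chapter 4 we show that this quotient loses nothing of small weight. The reason is that the kernel comes from Laplacians of nullity at least four, and these move in families of hyperplane complements. Chapter 5 concludes by induction on the number of edges.

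## 2 Graph motives with logarithmic coefficients

**1. The group $\mathcal Z$.** Let $\mathcal H$ be the Tannakian category of Betti and de Rham realizations, with mixed Hodge structure and real Frobenius $F_\infty$, in which motivic periods are defined [Br2]. We take Betti spaces with complex coefficients. Let $\mathcal G$ be the group of complex points of the Tannaka group of the Betti realization. It acts on a period $[M,\sigma,\eta]^{\mathfrak m}$ through $\sigma$.

The mixed Tate motives over $\mathbb Z$ form a full subcategory $MT(\mathbb Z)\subset\mathcal H$ closed under subquotients. The corresponding quotient $\mathcal G_{MT}$ of $\mathcal G$ is an extension of $\mathbb G_m$ by a free prounipotent group with one generator in each odd degree $\geq3$ [DG]. Set
$$
\mathcal Z=\{g\in\mathcal G:\ g \text{ commutes with } F_\infty \text{ on every object of } MT(\mathbb Z)\}.
$$

**Lemma 2.1.** *The motivic periods in $W_{14}$ fixed by $\mathcal Z$ are spanned by the five elements of theorem 1.1.*

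**Proof.** The group $\mathcal Z$ contains the kernel of $\mathcal G\to\mathcal G_{MT}$, so a fixed period is a period of $MT(\mathbb Z)$. Being semisimple, $F_\infty$ lies in a Levi subgroup $\mathbb G_m\subset\mathcal G_{MT}$, and the preimage of this subgroup lies in $\mathcal Z$. The periods of $MT(\mathbb Z)$ fixed by a Levi subgroup form a filtered space isomorphic to the ring of functions on the unipotent radical. Its $W_{14}$ has dimension five, corresponding to the words $\emptyset,3,5,33,7$.

On the other hand, $\zeta^{\mathfrak m}(2j+1)$ is a period of an extension of $\mathbb Q(-2j-1)$ by $\mathbb Q(0)$. Its Betti class is the unique $F_\infty$-invariant functional extending the identity of $\mathbb Q(0)$, and so is fixed by $\mathcal Z$. Hence the five elements are fixed. They are independent because their weights are distinct. $\square$

**2. The logarithmic local system.** For a split torus $T$ over $\mathbb Q$, let $\Lambda$ be the completion of $\mathbb C[\pi_1T]$ at the augmentation ideal $\mathfrak m$. The exponential identifies it with the ring of power series $\widehat{\mathrm{Sym}}\,H_1(T,\mathbb C)$. Let $\mathbb K$ be its field of fractions.

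Let $L$ be the local system of free $\Lambda$-modules of rank one whose fibre at $x$ is generated by the paths from $1$ to $x$. It has weights $\le0$, it is functorial for homomorphisms of tori, and $L_{xy}=L_x\otimes_\Lambda L_y$. Over the set of positive points of $T$ it has a canonical section. If $\dim T=n$, then
$$
R\Gamma(T;L)=\mathbb C(-n)[-n],\qquad R\Gamma_c(T;L)=\mathbb C(-n)[-2n]. \tag{3}
$$

The quotients $L/\mathfrak m^kL$ are realizations of symmetric powers of the Kummer motive. So the cohomology groups below are pro-objects of $\mathcal H$, and the standard maps between them are $\mathcal G$-equivariant [Ay], [H]. Their weights can be computed with mixed Hodge modules [Sa], [T].

These groups are finitely generated $\Lambda$-modules, on which $\mathcal G$ acts semilinearly. We fix a cocharacter of $\mathcal G$ splitting the weight filtration. Then each of these modules, and each $\mathcal G$-stable submodule, is the product of its weight spaces.

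**Lemma 2.2.** *Let $\mathcal F$ be a constructible complex on $T$.*

*a) The map $H^*_c(T;\mathcal F\otimes L)\to H^*(T;\mathcal F\otimes L)$ becomes an isomorphism over $\mathbb K$.*

*b) If $\mathcal F$ lies in perverse degrees $\ge0$, then $H^0_c(T;\mathcal F\otimes L)$ is torsion free.*

**Proof.** Part a) is the generic comparison theorem of Gabber and Loeser [GL].

For b), the reduction modulo $\mathfrak m$ of the perfect complex $R\Gamma_c(T;\mathcal F\otimes L)$ is $R\Gamma_c(T;\mathcal F)$. It vanishes in negative degrees by Artin's theorem [BBD]. So the minimal free model of our complex starts in degree $0$, and $H^0$ is a submodule of a free module. $\square$

**3. The modules $A_G$.** Let $G$ be any graph with $|E|=n+1\geq1$ edges. We use the variables $x_e=1/\alpha_e$ and the polynomial $\Phi_G(x)=\sum_F\prod_{e\in F}x_e$, summed over the maximal forests. Put
$$
T=\mathbb G_m^E/\mathbb G_m,\qquad Y=\{\Phi_G=0\}\subset T,\qquad U=T\setminus Y .
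$$

Call a smooth projective toric compactification $X$ of $T$ *admissible* if the closure $\overline Y$ contains no orbit. The blow-up of $\mathbb P^n$ used in [BEK], [Br1] is admissible, and by definition
$$
\mathrm{mot}_G=H^n(X\setminus\overline Y,\ \partial X\setminus\overline Y),\qquad \partial X=X\setminus T.
$$
The permutohedral variety $X_G$ is also admissible. Its boundary divisors are the products $X_\gamma\times X_{G/\gamma}$ for $\emptyset\ne\gamma\subsetneq E$. On such a divisor $\overline Y$ is the closure of $\{\Phi_\gamma\Phi_{G/\gamma}=0\}$.

For admissible $X$, let $j:U\to X\setminus\overline Y$ be the inclusion and set
$$
A_G=H^n_c(X\setminus\overline Y;\,Rj_*L)(n).
$$
This is the $n$-th homology of $U$ with coefficients in $L$, computed with locally finite chains whose closure in $X$ misses $\overline Y$. It does not depend on $X$. Indeed, two admissible compactifications are dominated by a third, and there the preimage of $\overline Y$ is again the closure of $Y$.

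The positive points of $T$, with the canonical section of $L$, give a class $\sigma_G\in A_G$. The augmentation $L\to\mathbb C$ maps $A_G$ to the Betti homology of $\mathrm{mot}_G$, and it takes $\sigma_G$ to the class with the same name in s. 1.2.

**Proposition 2.3.** *The module $A_G$ has weights $\le0$, and there is an exact sequence*
$$
0\longrightarrow H^n_c(U;L)(n)\longrightarrow A_G\xrightarrow{\ \partial\ }\bigoplus_{\emptyset\ne\gamma\subsetneq E}A_\gamma\,\widehat\otimes\,A_{G/\gamma}
$$
*in which $\partial\sigma_G=(\pm\,\sigma_\gamma\otimes\sigma_{G/\gamma})_\gamma$.*

**Proof.** Take $X=X_G$, and let $O$ be an orbit of codimension $k$. Apply (3) to its stabilizer. We find that $Rj_*L$ restricts on $O\setminus\overline Y$ to $L(-k)[-k]$, where $L$ now refers to the torus $O$.

The variety $O\setminus\overline Y$ is smooth and affine of dimension $n-k$. So it contributes nothing to $H^i_c(\,\cdot\,;Rj_*L)(n)$ for $i<n$, and only weights $\le0$ for $i=n$. This gives the bound on the weights. It also gives the vanishing of $H_c^i$, $i<n$, on every locally closed union of orbits.

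Hence the first arrow is injective. By the Mayer–Vietoris sequence, $H^n_c(\partial X\setminus\overline Y;Rj_*L)$ injects into the sum of the corresponding groups for the boundary divisors. The same local computation and the Künneth formula identify the latter, after the twist $(n)$, with $A_\gamma\widehat\otimes A_{G/\gamma}$. On chains $\partial$ is the boundary map. $\square$

**4. The corrected cycle.** Let $t_e\in H_1(T)\subset\Lambda$ be the class of the loop in the variable $x_e$. Set
$$
\theta(t)=\Bigl(\frac{\sinh(t/2)}{t/2}\Bigr)^{1/2},\qquad \tau_G=\prod_{e\in E}\theta(t_e)\cdot\sigma_G\ \in A_G .
$$
Note that $\theta$ is even, $\theta(0)=1$, and $\theta(2\pi ia)^{-2}=\Gamma(1+a)\Gamma(1-a)$. The map $\partial$ commutes with the $t_e$, so
$$
\partial\tau_G=(\pm\,\tau_\gamma\otimes\tau_{G/\gamma})_\gamma. \tag{4}
$$

Theorem 1.1 will follow from a statement that is better suited to induction.

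**Theorem 2.4.** *For every graph $G$ and every $g\in\mathcal Z$ one has $g\tau_G-\tau_G\in W_{-15}A_G$.*

## 3 Single-valued cycles

**1. The antidiagonal.** Let $G$ be connected and without loops, with vertex set $V$ and $n\ge1$. Put $\mathbb V=\mathbb C^V/\mathbb C\cdot(1,\dots,1)$, $P=\mathbb P(\mathbb V)$ and $d=\dim P$. Orient the edges and set $\ell_e(z)=z_u-z_v$ for $e=uv$.

Let $P^\circ\subset P$ be the complement of the hyperplanes $\ell_e=0$. The map $\ell=(\ell_e)$ embeds $P^\circ$ in $T$ as a closed subvariety. Since $\ell(z)\ell(\bar z)$ is a positive point of $T$, the submanifold $\{(z,\bar z)\}$ defines a class
$$
\Delta\in H^{2d}(P^\circ\times P^\circ;\,L\boxtimes_\Lambda L)(d)\otimes\mathbb K .
$$

**Lemma 3.1.** *The class $\Delta$ is fixed by $\mathcal Z$. The same holds with $L^{-1}$ in place of $L$.*

**Proof.** The groups $H^*(P^\circ;L/\mathfrak m^kL)$ are mixed Tate motives over $\mathbb Q$. A graphic arrangement is unimodular, so its wonderful compactification [DP] is smooth over $\mathbb Z$ with a relative normal crossing boundary. The functions $\ell_e/\ell_f$ are units over $\mathbb Z$. Hence these motives are unramified and belong to $MT(\mathbb Z)$ [DG, s. 1].

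The diagonal defines a class $\delta\in H^{2d}(P^\circ\times P^\circ;L\boxtimes_\Lambda L^{-1})(d)$. It is algebraic, so it is fixed by $\mathcal G$.

The sheaves $L^{-1}$ and $L$ are the same motivic sheaf, with $\Lambda$-structures that differ by $t\mapsto-t$. As $F_\infty$ also acts on $\Lambda$ by $t\mapsto -t$, it gives a $\Lambda$-linear isomorphism
$$
\psi:H^*(P^\circ;L^{-1})\to H^*(P^\circ;L),
$$
which commutes with $\mathcal Z$. In the Künneth decomposition over the field $\mathbb K$ we have $\Delta=\pm(1\otimes\psi)\delta$. The case of $L^{-1}$ is symmetric. $\square$

**2. Parallel and series edges.** Embed $C=\mathbb A^1\setminus\{0,1\}$ in $\mathbb G_m^2$ by $(y,1-y)$, so that $\Lambda=\mathbb C[[t_1,t_2]]$. Let $j:C\to\mathbb A^1$ be the inclusion. The module $B=H^1_c(\mathbb A^1;Rj_*L)(1)$ is free of rank one on the class $\beta$ of the interval $(0,1)$. Put
$$
u=\theta(t_1)\theta(t_2)/\theta(t_1+t_2).
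$$

**Lemma 3.2.** *The class $u\beta$ is fixed by $\mathcal Z$.*

**Proof.** The curve $C$ is the variety $P^\circ$ of a triangle. The $\mathbb K$-space $H^*(C;L)\otimes\mathbb K$ has dimension one and is spanned by $\beta$. So $\Delta$ is a multiple of $\beta\otimes\beta$. The factor is given by the classical formula
$$
\int_{\mathbb C}|y|^{2a-2}|1-y|^{2b-2}d^2y=\frac{\sin\pi a\,\sin\pi b}{\sin\pi(a+b)}\Bigl(\int_0^1y^{a-1}(1-y)^{b-1}dy\Bigr)^2
$$
with $(t_1,t_2)=2\pi i(a,b)$. Up to a nonzero constant,
$$
\Delta=\frac{t_1t_2}{t_1+t_2}\;u\beta\otimes u\beta .
$$
The group $\mathcal G$ acts on the fraction as on $\mathbb Q(1)$, which accounts for the difference of the Tate twists on the two sides. By lemma 3.1, $u\beta\otimes u\beta$ is fixed by $\mathcal Z$.

So for $g\in\mathcal Z$ we have $g(u\beta)=\pm u\beta$. The sign is $+$ because $\mathcal G$ acts trivially on $B/\mathfrak mB$. $\square$

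**Proposition 3.3.** *Let $G'$ be obtained from $G$ by replacing two parallel edges $e,f$, or the two edges $e,f$ at a vertex of degree two, by a single edge. Then there is a $\mathcal G$-equivariant map $A_{G'}\widehat\otimes B\to A_G$ taking $\tau_{G'}\otimes u\beta$ to $\tau_G$.*

**Proof.** Suppose that $e,f$ are parallel, and let $s$ be the variable of the new edge. Then $\Phi_G$ is $\Phi_{G'}$ evaluated at $s=x_e+x_f$. Consider the homomorphism $T_{G'}\times\mathbb G_m^2\to T_G$ given by $x_e=sy_1$, $x_f=sy_2$. Put
$$
X=\bigl(X_{G'}\times(\mathbb A^2\setminus0)\bigr)/\mathbb G_m,
$$
where $\mathbb G_m$ is the kernel of this homomorphism. This is a toric bundle over $\mathbb P^1$ which compactifies $T_G$.

Normalizing $y_1+y_2=1$, we identify its open subset $\{y_1+y_2\ne0\}$ with $X_{G'}\times\mathbb A^1$. This subset meets every orbit, and there $\overline Y_G=\overline Y_{G'}\times\mathbb A^1$. So $X$ is admissible.

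The open embedding and the functoriality of $L$ give the required map. It takes $\sigma_{G'}\otimes\beta$ to $\sigma_G$, and $t_s,t_1,t_2$ to $t_e+t_f,\ t_e,\ t_f$. Hence it takes $\theta(t_s)u$ to $\theta(t_e)\theta(t_f)$.

For edges in series the argument is the same in the variables $\alpha_e=1/x_e$, since $\theta$ is even. $\square$

In particular, let $D$ be the graph with two vertices joined by the edges of $E$, so that $\Phi_D=\sum x_e$. By induction, $\tau_D$ is fixed by $\mathcal Z$.

**3. The map $\kappa$.** We keep the notation of s. 3.1. The Laplacian of $G$ is the bilinear form $Q_x(z,w)=\sum_e x_e\ell_e(z)\ell_e(w)$ on $\mathbb V$. Its determinant is $\Phi_G(x)$. Put
$$
\widehat Y=\{(x,z)\in T\times P:\ Q_x(z,\cdot)=0\}.
$$
Restriction to $T$, followed by pull-back, defines an equivariant map
$$
\kappa:A_G\longrightarrow H^n(T,Y;L)(n)\longrightarrow H^n(T\times P,\widehat Y;L)(n)\otimes\mathbb K .
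$$

**Proposition 3.4.** *a) The class $\kappa(\tau_G)$ is fixed by $\mathcal Z$.*

*b) One has $H^n_c(U;L)=H^{n-1}_c(Y;L)$. A class in this group is killed by $\kappa$ if and only if its pull-back to $H^{n-1}_c(\widehat Y;L)$ is $\Lambda$-torsion.*

**Proof.** a) Let $H\subset T\times P\times P$ be the hypersurface $Q_x(z,w)=0$. Its complement is a bundle of affine $d$-spaces over the complement of $\widehat Y$. So integration over the last factor is an isomorphism
$$
H^{n+2d}(T\times P\times P,H;L)(n+d)\ \xrightarrow{\ \sim\ }\ H^n(T\times P,\widehat Y;L)(n).
$$
For positive $x$ we have $Q_x(z,\bar z)>0$. Hence the cycle $\Sigma=\{(x,z,\bar z):x>0\}$ misses $H$, and its class goes to $\kappa(\sigma_G)$.

On $T\times P^\circ\times P^\circ$ introduce the coordinates $y_e=x_e\ell_e(z)\ell_e(w)$. Then $H$ becomes $\{\sum y_e=0\}$, and $L_x=L_y\otimes L_{\ell(z)}^{-1}\otimes L_{\ell(w)}^{-1}$. The cycle $\Sigma$ becomes $\sigma_D\times\Delta$. So the restriction of $\prod\theta(t_e)\cdot\Sigma$ to this open subset is $\tau_D\otimes\Delta$, which is fixed by $\mathcal Z$.

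It remains to see that this restriction is injective over $\mathbb K$. Consider the groups relative to $H$, with coefficients in $L$:
$$
H_c^*(T\times P^\circ\times P^\circ)\to H_c^*(T\times P\times P)\to H^*(T\times P\times P)\to H^*(T\times P^\circ\times P^\circ).
$$

- The complement of $P^\circ\times P^\circ$ is a union of strata on each of which some $\ell_e(z)\ell_e(w)$ vanishes. Over such a stratum $H$ is invariant under scaling $x_e$, so $t_e$ kills the cohomology with compact supports. Thus the first arrow is an isomorphism over $\mathbb K$.
- The second arrow is an isomorphism over $\mathbb K$ by lemma 2.2a, since $P\times P$ is compact.
- The composite of all three is an isomorphism over $\mathbb K$ by the Künneth formula and lemma 2.2a, applied to each factor in the coordinates $(y,z,w)$.

Therefore the third arrow is an isomorphism over $\mathbb K$.

b) By (3), the groups $H^i_c(T;L)$ and $H^i_c(T\times P;L)$ vanish for $i\le n$. So
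$$
H^n_c(T,Y;L)=H^{n-1}_c(Y;L),\qquad H^n_c(T\times P,\widehat Y;L)=H^{n-1}_c(\widehat Y;L).
$$
Now apply lemma 2.2a. $\square$

## 4 Degenerate Laplacians and weights

This chapter is devoted to the following estimate.

**Theorem 4.1.** *Let $G$ be a connected simple graph in which every vertex has degree at least three. Then the kernel of $\kappa$ on $H^n_c(U;L)(n)$ has weights $\le-15$.*

We shall use two standard facts [BBD], [Sa].

(i) If the stalks of a sheaf have weights $\le w$, then its $H^i_c$ has weights $\le w+i$.

(ii) If $q:M'\to M$ is a morphism of smooth varieties, then $q^*[\dim M'-\dim M]$ takes perverse sheaves to perverse degrees $\geq0$.

**1. Reduction to corank three.** Let $M$ be the space of symmetric bilinear forms on $\mathbb V$, and put $m=\dim M$. Let $Z_r\subset M$ be the locus of corank $\ge r$. It has codimension $c_r=r(r+1)/2$. It is resolved by the variety of pairs consisting of a form and an $r$-dimensional subspace of its kernel.

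By Raicu's description of the equivariant $\mathcal D$-modules on $M$ [R, s. 4], the composition factors of $\mathcal O_M[1/\det]/\mathcal O_M$ are the intersection cohomology modules of the $Z_r$ with $r$ odd. They have trivial local systems, and each occurs once. Dually, the perverse sheaf
$$
\mathcal R=\ker\bigl(\mathbb C_{Z_1}[m-1]\to IC(Z_1)\bigr)
$$
has composition factors $IC(Z_r)(-k_r)$, $r=3,5,\dots$, for certain integers $k_r$. Since $IC(Z_1)$ is the part of $\mathbb C_{Z_1}[m-1]$ of top weight $m-1$, these factors have weights $\le m-2$. This means
$$
2k_r\le c_r-2. \tag{5}
$$

Setting one of the $x_e$ equal to $1$, we get a morphism $q:T\to M$, $x\mapsto Q_x$. Let $\widehat Y_r\to T$ be the pull-back of the resolution of $Z_r$, so that $\widehat Y_1=\widehat Y$. For a perverse sheaf $\mathcal F$ on $M$ write
$$
h(\mathcal F)=H^0_c(T;\,q^*\mathcal F[n-m]\otimes L).
$$
By the decomposition theorem and proper base change, $h(IC(Z_r))$ is a direct summand of $H_c^{n-c_r}(\widehat Y_r;L)$.

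There is an exact sequence
$$
h(\mathcal R)\longrightarrow H^{n-1}_c(Y;L)\longrightarrow h(IC(Z_1)).
$$
The second arrow factors through $H^{n-1}_c(\widehat Y;L)$, and its target is torsion free by (ii) and lemma 2.2b. By proposition 3.4b, the kernel of $\kappa$ therefore lies in the image of $h(\mathcal R)(n)$.

So every weight of this kernel has the form $w+2k_r-2n$, where $r\geq3$ is odd and $w$ is a weight of $H_c^{n-c_r}(\widehat Y_r;L)$. By (i) and (5) it is at most $-n-2$. This proves the theorem for $n\geq13$.

Suppose now that $n\le12$. Since $c_5=15>n$, only $r=3$ contributes. Put $\nu=n-6$. By (5) the weights are at most $w+4-2n=w-2\nu-8$. So it remains to prove

**Proposition 4.2.** *For $G$ as in theorem 4.1 and $\nu=n-6\le6$, the group $H^\nu_c(\widehat Y_3;L)$ has weights $\le2\nu-7$.*

**2. Rescaling the vertices.** Put $\varepsilon=1$ if $G$ is bipartite and $\varepsilon=0$ otherwise. Let $E_0\subset E$ be a spanning tree if $\varepsilon=1$. If $\varepsilon=0$, let it be a spanning tree together with an edge closing an odd cycle. Set
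$$
T_V=\mathbb G_m^V/\mathbb G_m,\qquad T_0=\{a\in\mathbb G_m^E:\ a_e=1\text{ for }e\in E_0\},
$$
and consider the homomorphism
$$
T_V\times T_0\to T,\qquad x_{uv}=a_{uv}z_uz_v.
$$
If $z_uz_v$ is constant on $E_0$, then $z$ is constant on each of the two colour classes of the tree. For $\varepsilon=0$ the two constants agree. Counting dimensions, we see that the homomorphism is surjective with kernel $\mathbb G_m^\varepsilon$.

Let $Y'$ be the pull-back of $\widehat Y_3$ to $T_V\times T_0$. Then $Y'\simeq\widehat Y_3\times\mathbb G_m^\varepsilon$. Write $L_V,L_0$ for the logarithmic sheaves of $T_V,T_0$. By (3), proposition 4.2 is equivalent to the following statement:
$$
H_c^{\nu+2\varepsilon}(Y';\,L_V\boxtimes L_0)\ \text{ has weights }\le2\nu-7+2\varepsilon. \tag{6}
$$

Let $\mathbb M\simeq T_0\times\mathbb A^V$ be the variety of symmetric $V\times V$ matrices $a$ with the following entries:

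- the entries on the edges form a point of $T_0$;
- the diagonal entries are arbitrary;
- the other entries are zero.

It is smooth and affine of dimension $n+1+\varepsilon$.

For a point of $T_V\times T_0$ there is a unique choice of the diagonal with $az=0$. Then $\mathrm{diag}(z)\,a\,\mathrm{diag}(z)$ is minus the Laplacian matrix of $x$. So three-dimensional subspaces of $\ker Q_x$ correspond to four-dimensional subspaces of $\ker a$ containing $z$. We get a map
$$
\pi:Y'\longrightarrow S=\{(a,N):\ a\in\mathbb M,\ N\subset\ker a,\ \dim N=4\}
$$
with fibres $\mathbb P(N)\cap T_V$. Its image is the open subset $S^\circ$ where $N$ lies in no coordinate hyperplane. The map is smooth, and its nonempty fibres are hyperplane complements in $\mathbb P^3$.

**3. The contribution of the fibres.**

**Lemma 4.3.** *Let $F$ be a nonempty intersection of a linear subspace of a projective space with the coordinate torus $T'$. For $j\ge1$, the group $H_j(F;L)$ has weights $\le-2j-2$.*

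**Proof.** By Brieskorn's theorem [Bri], the ring $H^*(F)$ is generated by the image of $H^1(T')$. So $H_j(F)$ is pure of weight $-2j$, and the cap product $H_j(F)\to H_{j-1}(F)\otimes H_1(T')$ is injective. This cap product is the connecting homomorphism for $L/\mathfrak m^2L$.

Hence $H_j(F;L)\to H_j(F)$ is zero, and $H_j(F;L)$ is a quotient of $H_j(F;\mathfrak mL)$. The latter has weights $\le-2j-2$. $\square$

We apply the Leray spectral sequence of $\pi$ to (6). The nonzero stalks of $R^b\pi_!L_V$ have the form $H_{6-b}(F;L_V)(-3)$. For $b<6$ they have weights $\le2b-8$ by the lemma. For $b=6$ the augmentation gives a surjection $R^6\pi_!L_V\to\mathbb C_{S^\circ}(-3)$, and the stalks of its kernel again have weights $\le4=2b-8$.

By (i), a sheaf in degree $b$ with stalks of weights $\le 2b-8$ contributes to the group in (6) only weights
$$
\le(\nu+2\varepsilon-b)+(2b-8).
$$
This is at most $2\nu-7+2\varepsilon$ provided that $b\le\nu+1$.

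If $\varepsilon=0$, only $b\le\nu$ can contribute. If $\varepsilon=1$ and $G\ne K_{3,3}$, then one side of $G$ has at least four vertices. So $|E|\geq12$, $\nu\geq5$ and $b\le6\le\nu+1$.

Thus, for $G\neq K_{3,3}$, only the contribution of $\mathbb C_{S^\circ}(-3)$ remains. It vanishes by the next lemma.

**4. The contribution of the base.**

**Lemma 4.4.** *One has $H^i_c(S^\circ;L_0)=0$ for $i=\nu+2\varepsilon-6$.*

**Proof.** Note that $i\le2\varepsilon\le2$. If $N\subset\{z_u=0\}$, then the condition $aN=0$ does not involve $a_{uu}$. So $S\setminus S^\circ$ is a union of strata, each a product with $\mathbb A^1$, and $H^j_c(S\setminus S^\circ;L_0)=0$ for $j\le1$. It is therefore enough to show that $H^i_c(S;L_0)=0$.

Let $Z'_r$ be the locus of corank $\geq r$ in the space of all symmetric $V\times V$ matrices, and let $p$ be the resolution of $Z_4'$. Then $S\to\mathbb M$ is a base change of $p$. By the decomposition theorem
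$$
Rp_*\mathbb C=IC(Z_4')[-\dim Z_4']\oplus\mathcal C .
$$
Since $Z_4'$ has codimension $10$, fact (ii) and Artin's theorem on $\mathbb M$ show that the first summand contributes nothing in degrees below $\dim\mathbb M-10=\nu-3+\varepsilon$. This bound exceeds $i$.

The fibres of $p$ are Grassmannians. So $R^0p_*\mathbb C=\mathbb C_{Z_4'}$ belongs to the first summand, $R^1p_*\mathbb C=0$, and $R^2p_*\mathbb C=\mathbb C_{Z_5'}(-1)$. Hence $\mathcal C$ contributes nothing if $i\le1$. If $i=2$, it contributes a direct summand of $H^0_c(\mathbb M\cap Z_5';L_0)(-1)$. This group vanishes unless the affine variety $\mathbb M\cap Z_5'$ has an isolated point.

Suppose that $i=2$ and that $a$ is such a point. Then $G$ is bipartite with $13$ edges. Multiplying the diagonal entries by $\lambda$ on one side of $G$ and by $\lambda^{-1}$ on the other preserves both $\mathbb M$ and the rank. So $a$ has zero diagonal, and its rank is twice the rank of its off-diagonal block.

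Each side of $G$ has at most four vertices, so $a$ has rank at most three, and the block has rank one. The block has no zero row or column, so all its entries are nonzero. Then $G$ is complete bipartite with $9$, $12$ or $16$ edges, a contradiction. $\square$

**5. The graph $K_{3,3}$.** Here $\nu=2$, and the points of $\widehat Y_3$ lie over Laplacian matrices of rank $\le2$. Let $1,2,3$ be the vertices of one side.

Suppose that the diagonal entry at $1$ is nonzero. Its Schur complement is symmetric of rank $\le1$. Its rows $2$ and $3$ are nonzero, while its $(2,3)$ entry is zero. This is impossible.

So the diagonal vanishes and the rank is exactly two. It follows that $x_{uv}=p_uq_v$ with $\sum p_u=\sum q_v=0$. Thus $\widehat Y_3=C\times C$, where $C$ is a line in a two-dimensional torus, and the product of the two tori is a subtorus of $T$.

By lemma 4.3 and the Künneth formula, $H_2(C\times C;L)$ has weights $\le-8$. Hence $H^2_c(\widehat Y_3;L)=H_2(C\times C;L)(-2)$ has weights $\le-4<2\nu-7$.

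Proposition 4.2 and theorem 4.1 are proved.

## 5 Proof of theorems 2.4 and 1.1

**1. Proof of theorem 2.4.** We use induction on $|E|$. If $|E|=1$, then $A_G=\mathbb C$ with trivial action. If $G$ has two parallel edges, or two edges in series, the statement follows from lemma 3.2, proposition 3.3 and the induction hypothesis.

In the remaining cases, fix $g\in\mathcal Z$. Let $\xi$ be the sum of the components of $g\tau_G-\tau_G$ of weights $\geq-14$. We have to show that $\xi=0$.

The modules $A_\gamma$ and $A_{G/\gamma}$ have weights $\le0$. So (4) and the induction hypothesis give $\partial(g\tau_G-\tau_G)\in W_{-15}$, that is, $\partial\xi=0$. By proposition 2.3,
$$
\xi\in H^n_c(U;L)(n).
$$

Suppose first that the cycle matroid of $G$ is disconnected. Then $\Phi_G$ is homogeneous in a nonempty proper subset of the variables. So $U\simeq U'\times\mathbb G_m$, with $U'$ smooth and affine of dimension $n-1$. By (3), $H^n_c(U;L)=H^{n-2}_c(U';L)(-1)=0$.

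Otherwise, after discarding isolated vertices, $G$ is connected and simple, and all its degrees are at least three. By proposition 3.4a, $g\tau_G-\tau_G$ lies in the kernel of $\kappa$. This kernel is a $\mathcal G$-stable submodule, so it contains $\xi$. By theorem 4.1, $\xi$ has weights $\le-15$. Hence $\xi=0$. $\square$

**2. Proof of theorem 1.1.** The map $\eta\mapsto[\mathrm{mot}_G,\sigma_G,\eta]^{\mathfrak m}$, summed over $G$, is equivariant for the de Rham Galois group. So it is strict for the weight filtration, and $W_{14}\mathcal{FP}$ is spanned by the periods with $\eta\in W_{14}$.

The augmentation takes $\tau_G$ to the Betti class $\sigma_G$ of $\mathrm{mot}_G$. By theorem 2.4, for $g\in\mathcal Z$ the functional $g\sigma_G-\sigma_G$ vanishes on $W_{14}\mathrm{mot}_G$. Therefore $[\mathrm{mot}_G,\sigma_G,\eta]^{\mathfrak m}$ is fixed by $\mathcal Z$ whenever $\eta\in W_{14}$. It remains to apply lemma 2.1. $\square$

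## REFERENCES

[Ay] Ayoub J.: *Note sur les opérations de Grothendieck et la réalisation de Betti*, J. Inst. Math. Jussieu 9 (2010).

[BB] Belkale P., Brosnan P.: *Matroids, motives, and a conjecture of Kontsevich*, Duke Math. J. 116 (2003).

[BBD] Beilinson A., Bernstein J., Deligne P.: *Faisceaux pervers*, Astérisque 100 (1982).

[BBKP] Bitoun T., Bogner C., Klausen R. P., Panzer E.: *Feynman integral relations from parametric annihilators*, Lett. Math. Phys. 109 (2019).

[BC] Baikov P., Chetyrkin K.: *The structure of generic anomalous dimensions and no-π theorem for massless propagators*, JHEP 06 (2018), 141.

[BD] Brown F., Dupont C.: *Single-valued integration and superstring amplitudes in genus zero*, Comm. Math. Phys. 382 (2021).

[BEK] Bloch S., Esnault H., Kreimer D.: *On motives associated to graph polynomials*, Comm. Math. Phys. 267 (2006).

[BK] Broadhurst D., Kreimer D.: *Knots and numbers in $\phi^4$ theory to 7 loops and beyond*, Int. J. Mod. Phys. C 6 (1995).

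[Br1] Brown F.: *Feynman amplitudes, coaction principle, and cosmic Galois group*, Commun. Number Theory Phys. 11 (2017).

[Br2] Brown F.: *Notes on motivic periods*, Commun. Number Theory Phys. 11 (2017).

[Br3] Brown F.: *Single-valued motivic periods and multiple zeta values*, Forum Math. Sigma 2 (2014).

[Bri] Brieskorn E.: *Sur les groupes de tresses*, Séminaire Bourbaki, exp. 401 (1971/72).

[BS] Brown F., Schnetz O.: *A K3 in $\phi^4$*, Duke Math. J. 161 (2012).

[DG] Deligne P., Goncharov A.: *Groupes fondamentaux motiviques de Tate mixte*, Ann. Sci. École Norm. Sup. 38 (2005).

[DP] De Concini C., Procesi C.: *Wonderful models of subspace arrangements*, Selecta Math. 1 (1995).

[G] Goncharov A.: *Volumes of hyperbolic manifolds and mixed Tate motives*, J. Amer. Math. Soc. 12 (1999).

[GL] Gabber O., Loeser F.: *Faisceaux pervers $\ell$-adiques sur un tore*, Duke Math. J. 83 (1996).

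[H] Huber A.: *Realization of Voevodsky's motives*, J. Algebraic Geom. 9 (2000); corrigendum, 13 (2004).

[KLT] Kawai H., Lewellen D., Tye S.-H.: *A relation between tree amplitudes of closed and open strings*, Nuclear Phys. B 269 (1986).

[P] Portner J.-L.: *Graph integrals, Feynman periods, and single-valued multiple zeta values*, arXiv:2607.25595.

[PS] Panzer E., Schnetz O.: *The Galois coaction on $\phi^4$ periods*, Commun. Number Theory Phys. 11 (2017).

[R] Raicu C.: *Characters of equivariant $\mathcal D$-modules on spaces of matrices*, Compositio Math. 152 (2016).

[Sa] Saito M.: *Mixed Hodge modules*, Publ. RIMS 26 (1990).

[Sch] Schnetz O.: *Quantum periods: a census of $\phi^4$-transcendentals*, Commun. Number Theory Phys. 4 (2010).

[T] Tubach S.: *On the Nori and Hodge realisations of Voevodsky motives*, arXiv:2309.11999.
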